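# Cutoff for random and systematic scan Metropolis algorithms on partitions in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Metropolis algorithm for the measure proportional to $\theta^{\text{volume}}$ on the $d$-dimensional partitions inside a given shape. For every $d$ and every $\theta<1$, the random scan and all systematic scans need order $n$ sweeps, where $n$ is the length of the longest chain of cells in the shape. The random scan and the raster scans have a cutoff. The proofs use monotonicity in place of exact formulas.

## 1. Introduction

How much can be said about a scanning strategy when the chain cannot be diagonalized? Consider a column of $n$ blocks, in which removing the top block is more likely than adding one. Its height is a biased random walk, which reaches equilibrium abruptly after a time of order $n$. We ask whether the same is true for a pile of blocks in the corner of a $d$-dimensional room, however weak the bias.

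For $d=2$ this is a projection of the Metropolis walk on the symmetric group studied by Diaconis and Ram [DR]. They analyzed two systematic scans through the Iwahori–Hecke algebra and conjectured that the random scan takes the same order of time. The conjecture was proved in [BBHM], and the cutoff was found in [LL]. The algebraic structure behind this case has no known counterpart for the dynamics when $d\ge3$.

Let $\mathbb N=\{0,1,2,\dots\}$, order $\mathbb Z^d$ coordinatewise, and put $|x|=x_1+\dots+x_d$. A *partition* is a finite down-set of $\mathbb N^d$, and its elements are *cells*. The cases $d=2,3,4$ are Young diagrams, plane partitions and solid partitions. Fix a nonempty partition $\Lambda$ and $0<\theta<1$. On the partitions $I\subseteq\Lambda$ define
$$\pi(I)=\frac{\theta^{\#I}}{\sum_{J\subseteq\Lambda}\theta^{\#J}},\qquad\text{and let}\quad n=1+\max_{x\in\Lambda}|x|. \tag{1.1}$$
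A *visit* to a cell $x$ proposes "present" or "absent" by a fair coin and applies the Metropolis rule. Equivalently, each visit carries an independent mark:
$$\text{remove }x\ \text{ with probability }\tfrac12,\qquad \text{add }x\ \text{ with probability }\tfrac\theta2,\qquad\text{otherwise do nothing}. \tag{1.2}$$
The instruction is carried out if the result is a partition inside $\Lambda$.

Time is measured in *sweeps*. In the *random scan*, each cell is visited at the times of an independent rate one Poisson process. In a *systematic scan*, each sweep visits every cell once in a prescribed order, which may change from sweep to sweep. Either way a sweep costs $\#\Lambda$ visits on average.

A scan is *homogeneous* if it is the random scan, or if every sweep follows a translation invariant total order of $\mathbb Z^d$. Examples are the lexicographic (raster) scan, its reverse, and the back and forth scan that alternates the two. Let $D(t)$ be the total variation distance to $\pi$ after $t$ sweeps from the worst starting state.

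**Theorem 1.3.** *Fix $d\ge1$ and $0<\theta<1$. There are constants $c,C>0$, depending only on $d$ and $\theta$, with the following properties.*

*(a) For every $\Lambda$, for the random scan and for every systematic scan,*
$$D(t)\le e^{Cn-ct}.$$
*Conversely, $D(\lfloor n/4\rfloor)\to1$ as $n\to\infty$, uniformly in $\Lambda$ and in the scan.*

*(b) Every homogeneous scan has a cutoff. For each $\Lambda$ with $n\ge C$ there are integers $t_*$ and $w\le Cn^{1-2^{-d}}(\log n)^4$ such that*
$$D(t_*-1)\ge1-C/n\qquad\text{and}\qquad D(t_*+w)\le C/n .$$

*(c) For the random scan on the cube $\{0,\dots,M-1\}^d$, the ratio $t_*/M$ converges to a constant in $(0,\infty)$ as $M\to\infty$.*

For the random scan, the order of the mixing time was known for $d=2$, for $\theta$ small in terms of $d$, and up to logarithmic factors for $d=3$. To our knowledge no polynomial bound was known for $d\ge4$ and $\theta$ near $1$, and cutoff was not known for any $d\ge3$. References are in Section 2c. By (a), the choice of scan can affect only the constant. Proposition 5.7 shows that it does: in a box, reversing the raster changes the cutoff time by $n+o(n)$ sweeps.

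Two ideas drive the proofs. First, if the cells on a sparse grid are frozen and the others come to equilibrium, an exponentially weighted volume contracts. This needs no decay of correlations and gives (a). Second, martingale estimates locate the surface of the pile, but they miss thin layers along the walls, and such a layer can take order $n$ sweeps to disappear. We show that a stack of thin layers recedes almost as fast as a single layer. Induction over the faces of the orthant then gives (b).

We do not evaluate the constant in (c), and we do not expect the window in (b) to be optimal. Also, the proposal in [DR] always attempts a flip, while (1.2) does so half of the time. For the random scan this is only a change of time scale. For systematic scans it is a real restriction, because we need the monotonicity of (1.2).

Section 2 gives background and the one estimate on $\pi$ that is needed. Section 3 proves (a). Section 4 gives a concentration estimate, which Section 5 uses to prove (b). Section 6 proves (c). Throughout, $c$, $C$ and implied constants depend only on $d$ and $\theta$.

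## 2. Probabilistic background

This section describes the coupling and the censoring inequality, reviews earlier work, and bounds the size of a partition at equilibrium.

### 2a. Monotone chains

Run the chain from all starting states with the same visits and marks. This preserves inclusion. Indeed, let $I\subseteq J$. If a visit adds $x$ to $I$, then $J$ contains $x$ afterwards. If it removes $x$ from $J$, then $I$ lacks $x$ afterwards.

Let $\tau$ be the time at which the chain first hits $\emptyset$. For a systematic scan, $\tau$ is the number of the sweep in which this happens. When the copy started at $\Lambda$ is empty, all copies agree. Hence
$$D(t)\le P_\Lambda(\tau>t). \tag{2.1}$$

A visit (1.2) does nothing with probability $(1-\theta)/2$, and otherwise resamples the cell from $\pi$ given the other cells. After conditioning on which visits resample, the censoring inequality of Peres and Winkler [PW, Theorem 1.1 and the remark following it] takes this form.

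**Theorem 2.2.** *Suppose the initial law has an increasing density with respect to $\pi$. Omit some visits, chosen independently of the initial state and of the marks. Then the expectation of any increasing function of the final state does not decrease.*

In particular, the chain started at $\Lambda$ is stochastically decreasing in time.

### 2b. Scanning strategies

For general Gibbs samplers the running times of systematic and random scans can differ by polynomial factors. Gaitonde and Mossel [GM] give comparison theorems and review the examples. Peres and Winkler [PW] compare scans in monotone systems. Cutoff for systematic scans has been proved for some special models, including walks in the Hecke algebra [AW] and the mean-field Potts model [BR].

### 2c. Other descriptions of the walk

When $\Lambda$ is a $k\times(N-k)$ rectangle, the boundary of $I$ encodes $k$ particles on $N$ sites. The random scan is then the asymmetric exclusion process. Up to a time change, it is obtained from the walk of [DR] on $S_N$ by recording the set of positions of the $k$ lowest cards.

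For $d=3$ the states are lozenge tilings. Caputo, Martinelli and Toninelli [CMT] proved a uniform spectral gap for every $\theta<1$, and showed that the mixing time in a box is linear up to logarithmic factors. Greenberg, Pascoe and Randall [GPR] (see also [GRS]) treated all dimensions, assuming for $d\ge3$ that $\theta$ is small in terms of $d$.

The weight $V$ below is modeled on the exponential metric of [GPR]. Censoring along a randomly placed grid is a device from [PW]. A recent paper on the North-East model [NE] also deduces cutoff from concentration of a passage time, for different dynamics.

### 2d. Properties of the stationary distribution

The first lemma is known in sharper form [BPA]. We include a short proof.

**Lemma 2.3.** *For $0<\zeta<1$, the sum $Z(\zeta)=\sum_I\zeta^{\#I}$ over all partitions in $\mathbb N^d$ is finite.*

*Proof.* We show by induction on $d$ that at most $\exp(Ck^a)$ partitions have $k$ cells, for some $a=a(d)\in(0,1)$. This is clear for $d=1$.

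Let $d\ge2$ and $a=a(d-1)$. Every cell $x$ of such a partition satisfies $\prod(x_i+1)\le k$, so some $x_i+1\le k^{1/d}$. The partition is therefore determined by $r\le dk^{1/d}$ slices. These are $(d-1)$-dimensional partitions of total size at most $dk$. Their sizes can be chosen in at most $(k+1)^r$ ways. Given the sizes, concavity bounds the number of choices by $\exp(Cr^{1-a}(dk)^a)$. So we can take $a(d)=a+(1-a)/d<1$. ∎

Put
$$\lambda=\theta^{-1/4}\qquad\text{and}\qquad V(I)=\sum_{x\in I}\lambda^{|x|}.$$

**Lemma 2.4.** *Let $F\subseteq G$ be partitions, and choose a partition $J$ with $F\subseteq J\subseteq G$ with probability proportional to $\theta^{\#J}$. Then*
$$EV(J)\le C_1(1+V(F)),$$
*where $C_1$ depends only on $d$ and $\theta$. In particular $\pi\{J:x\in J\}\le C_1\lambda^{-|x|}$.*

*Proof.* Let $u\in\mathbb N^d\setminus F$ and $x\ge u$. Cut $J$ into its parts outside and inside the cone $u+\mathbb N^d$. The cone misses $F$, so the outside part is again a partition between $F$ and $G$. The inside part is a translate of a partition, and it has more than $|x-u|$ cells if $x\in J$. The two parts determine $J$. Hence
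$$P(x\in J)\le\sum_{\#I>|x-u|}\theta^{\#I}\le Z(\sqrt\theta)\,\lambda^{-2|x-u|}.$$
It follows that the cone at $u$ contributes at most $Z(\sqrt\theta)(1-1/\lambda)^{-d}\lambda^{|u|}$ to $EV(J)$.

The cones at the minimal elements $u$ of $\mathbb N^d\setminus F$ cover $J\setminus F$. Each such $u$ is the origin or an upper neighbor of a cell of $F$. So the sum of $\lambda^{|u|}$ over them is at most $1+d\lambda V(F)$. ∎

## 3. The order of the running time

This section proves a drift inequality valid for all scans and deduces Theorem 1.3(a).

**Proposition 3.1.** *For every $\Lambda$, every scan and every starting state $I$,*
$$E_IV(I_t)\le C+Ce^{-ct}V(I)\qquad\text{and}\qquad P_I(\tau>t)\le C(1+V(I))e^{-ct}.$$

*Proof.* Fix an integer $L\ge 4C_1d(1-1/\lambda)^{-d}$. Choose $z$ uniformly in $\{0,\dots,L-1\}^d$, and let
$$S=\{x:\ x_i\equiv z_i \bmod L\ \text{ for some }i\}.$$
The complement of $S$ consists of cubes of side $L-1$, no two of which are adjacent. We call them blocks.

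Start at $I$ and omit all visits to $S$. The partitions in $\Lambda$ that agree with $I$ on $S$ are exactly those between two partitions $F$ and $G$, where $F$ is the down-set generated by $I\cap S$. Summing a geometric series below each cell of $I\cap S$ gives
$$V(F)\le(1-1/\lambda)^{-d}\,V(I\cap S).\tag{3.2}$$

The condition of being a partition involves only adjacent cells. So the conditional law of $\pi$ given the cells of $S$ is a product over the blocks, and each block evolves on its own.

If a block is not in its minimal state, any maximal cell among its present cells outside $F$ can be removed. Thus, with probability bounded below in terms of $L$, the block reaches its minimal state from every start within $L^d$ sweeps, whatever the scan. Each state of the block has equilibrium probability at least $(\theta/2)^{L^d}$. Consequently there is an integer $s=s(d,\theta)$ such that, after $s$ sweeps, each state of each block has at most twice its equilibrium probability.

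Since $V$ is a sum over cells, Lemma 2.4 bounds its expectation after these $s$ sweeps by $2C_1(1+V(F))$. A given cell lies in $S$ with probability at most $d/L$. Averaging over $z$ and using (3.2), we get the bound $2C_1+V(I)/2$. Now repeat with a fresh grid every $s$ sweeps. From any initial law, this censored chain $J_t$ satisfies
$$EV(J_{js})\le4C_1+2^{-j}EV(J_0).$$

Let $J_0$ have the law $\pi$ conditioned to contain $I$. Its density is increasing, and $EV(J_0)\le C_1(1+V(I))$ by Lemma 2.4. The chain from $I$ lies below the uncensored chain from $J_0$. Theorem 2.2, with the visits after time $s\lfloor t/s\rfloor$ also omitted, gives the first inequality.

For the second, choose constants $b\ge1$ and an integer $t_0\ge4b$ such that $E_IV(I_{t_0})\le b+V(I)/2$ for all $I$. If $V(I)\le4b$, then $I$ has at most $4b$ cells. It is emptied by time $t_0$ if all its cells are visited in each sweep and every mark on $I$ and its neighbors says "remove". So $P_I(\tau\le t_0)\ge\delta$ for a constant $\delta>0$.

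With $\beta=2b/\delta$, it follows that
$$E_I\big[V(I_{t_0})+\beta;\ \tau>t_0\big]\le\begin{cases}V(I)/2+(1-\delta/2)\beta,&V(I)\le4b,\\ 3V(I)/4+\beta,&V(I)>4b.\end{cases}$$
In both cases this is at most $\rho\,(V(I)+\beta)$ for a constant $\rho<1$. The constants do not depend on the scan, so the bound can be iterated. ∎

*Proof of Theorem 1.3(a).* The upper bound follows from (2.1), Proposition 3.1 and $V(\Lambda)\le n^d\lambda^n$.

For the lower bound, start at $\Lambda$ and take a chain of cells $x^0<x^1<\dots<x^{n-1}$ in $\Lambda$. The first removal of $x^j$ needs a "remove" mark at $x^j$ after the first removal of $x^{j+1}$. For the random scan, the waits for these marks are independent exponentials of mean $2$. For a systematic scan, every visit with another mark costs a sweep, and the numbers of such visits are independent geometric variables of mean $1$.

By the law of large numbers, $x^{\lfloor n/2\rfloor}$ is present at time $\lfloor n/4\rfloor$ with probability tending to $1$. Under $\pi$ this probability tends to $0$, by Lemma 2.4. ∎

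**Remark 3.3.** Letting $t\to\infty$ in (a) shows that the random scan has spectral gap at least $c$, uniformly in $\Lambda$. The upper bound in (a) also holds when each cell has its own parameter $\theta_x\le\theta$, since that chain can be coupled to lie below ours.

## 4. Surfaces between a floor and a ceiling

From now on the scan is homogeneous, and visits and marks are extended to all of $\mathbb Z^d$. For a systematic scan we place the visits of sweep $t+1$ inside the time interval $(t,t+1)$; only finitely many cells will matter. This section introduces the comparison processes and bounds their fluctuations.

### 4a. Preliminaries

Let $1\le m\le d$ and $\mathbf 1=(1,\dots,1)$. A *surface* is a down-set $A$ of $\mathbb Z^m$ other than $\emptyset$ and $\mathbb Z^m$. Its height at $y$ is
$$h_A(y)=\max\{r:\ y+r\mathbf 1\in A\}.$$
Write $A+r$ for $A+r\mathbf 1$. We say that $A'$ is *within $r$* of $A$ if $A-r\subseteq A'\subseteq A+r$, that is, if all heights differ by at most $r$.

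Take surfaces $G\supseteq F_0\supseteq F_1\supseteq\cdots$, a *ceiling* and a sequence of *floors*. The cells of $G\setminus\bigcap_tF_t$ are called *free*, and we assume there are finitely many. The *constrained process* $Y$ starts at a surface between $F_0$ and $G$ and follows (1.2). During $(t,t+1)$ it carries out an instruction only if the result is a surface between $F_t$ and $G$. It is driven by the visits in a translate of a fixed $m$-dimensional coordinate subspace of $\mathbb Z^d$.

We use three facts.

1. With the same visits and marks, $Y$ is increasing in its start, its floors and its ceiling.
2. By homogeneity, the law of $Y$ does not depend on the translate. Adding $r$ to the start, floors and ceiling gives a process with the law of $Y+r$.
3. Given the past at an integer time, for each $y$ and each integer $r\ge1$,
$$P(\text{the height at }y\text{ moves by at least }r\text{ during the next sweep})\le2^{1-r}.\tag{4.1}$$

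To see (4.1), note that such a move requires either a "remove" mark at each of the top $r$ cells of the diagonal through $y$, or an "add" mark at each of the next $r$ cells above them.

### 4b. Concentration

The *median* of a random down-set is the set of cells that it contains with probability at least $1/2$. This is again a down-set. The next proof exposes one sweep at a time, a standard method for monotone evolutions (see, for example, [GZ]).

**Lemma 4.2.** *Let $Y$ be a constrained process with a deterministic start and at most $n^d$ free cells, and let $B_t$ be the median of $Y_t$. Let $1\le s\le n^2$ be an integer and $K=\lceil C\sqrt s\,(\log n)^2\rceil$. For large $n$, with probability at least $1-n^{-d-2}$, the surface $Y_u$ is within $K$ of $B_{\lfloor u\rfloor}$ at all times $u\in[0,s]$. At integer times $t\le s$, the heights of $B_t$ differ from the mean heights of $Y_t$ by at most $K$.*

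*Proof.* Fix $y$ and an integer $t\le s$. Let $g_j(A)$ be the mean of $h_{Y_t}(y)$ when the process is restarted from $A$ at time $j$. By facts 1 and 2, $|g_j(A)-g_j(A')|\le r$ when $A'$ is within $r$ of $A$.

Let $\delta_j$ be the largest displacement of any height during sweep $j$. By (4.1), its conditional tail is at most $n^d2^{1-r}$. So $\|\delta_j\|_p\le C\log n$ for $p=\lceil\log n\rceil$.

Comparing with $g_j(Y_{j-1})$ shows that the $j$th increment of the martingale $g_j(Y_j)$ is at most $\delta_j+E[\delta_j\mid Y_{j-1}]$ in absolute value. Burkholder's inequality [Bu] states that martingale differences $\xi_j$ satisfy $\|\sum\xi_j\|_p\le(p-1)(\sum\|\xi_j\|_p^2)^{1/2}$ for $p\ge2$. Therefore
$$\|h_{Y_t}(y)-Eh_{Y_t}(y)\|_p\le C\sqrt s\,(\log n)^2.$$
By Markov's inequality, a deviation of $e^{2d+5}$ times this size has probability at most $n^{-2d-5}$. In particular the median height is that close to the mean.

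Now take a union bound over $t$ and over the at most $n^d$ diagonals that contain a free cell. The bound (4.1) handles the times inside a sweep. ∎

## 5. Cutoff

This section shows that the whole pile, including its thin parts along the walls, stays close to its median. Theorem 1.3(b) then follows from Proposition 3.1.

### 5a. Induction over the faces

Start the chain $I_t$ at $\Lambda$, and let $Q_t$ be the median of $I_t$. By Theorem 2.2, $Q_t$ decreases with $t$. By Proposition 3.1 we can fix an integer $C_0$ with $EV(I_{C_0n})\le C$. Put $T=2C_0n$. We assume that $n$ is large, and call an event *likely* if it has probability $1-O(1/n)$.

Let $\mathcal E(m,R)$ be the event that, for all integers $0\le t\le T$ and all $x\in\mathbb N^d$ having at least $m$ coordinates $\ge R$,
$$x\in I_t\ \Rightarrow\ (x-R\mathbf 1)_+\in Q_t\qquad\text{and}\qquad x\in Q_t\ \Rightarrow\ (x-R\mathbf 1)_+\in I_t.\tag{5.1}$$
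Positive parts are taken coordinatewise. This event increases with $R$, and $\mathcal E(d+1,1)$ holds vacuously. We will pass from $m+1$ to $m$.

Fix a set $U$ of $m$ coordinates and let $W$ be its complement. Write cells as $(y,a)$ with $y\in\mathbb Z^U$ and $a\in\mathbb N^W$. The *layer* of a partition $I$ at $a$ is the surface
$$I^a=\{y:(y,a)\in I\}\cup(\mathbb Z^U\setminus\mathbb N^U).$$
Given an integer $R$, and with $e_i$ the unit vectors, define
$$G=\Lambda^0\qquad\text{and}\qquad F_t=(\mathbb Z^U\setminus\mathbb N^U)\cup\bigcup_{i\in W}Q_t^{Re_i}.\tag{5.2}$$
So $F_t$ is the part of the face over which the median pile has thickness greater than $R$. Let $Y$ be the constrained process with this ceiling and these floors, started at $G$.

**Proposition 5.3.** *Let $1\le m\le d$ and $1\le R\le n$, and suppose $\mathcal E(m+1,R)$ is likely. There is an integer $\Delta$ with $R\le\Delta\le C\sqrt{nR}\,(\log n)^2$ such that:*

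*(a) For each $U$ of size $m$ there are deterministic surfaces $B_t$ for which it is likely that $I_t^0$ and $Y_t$ are within $\Delta$ of $B_t$ at all integer times $t\le T$. Moreover $Q_t^0$ is within $\Delta$ of $B_t$.*

*(b) The event $\mathcal E(m,2\Delta)$ is likely.*

*Proof.* Let $s=\lceil n/R\rceil$, and take $K$ from Lemma 4.2.

*Step 1: the thick part.* On $\mathcal E(m+1,R)$, at integer times and for $i\in W$,
$$F_t-R\subseteq I_t^0\qquad\text{and}\qquad I_t^{2Re_i}\subseteq F_t+R.$$
For $y\ge R\mathbf 1$ this follows by applying (5.1) to the cells $(y,Re_i)$ and $(y,2Re_i)$. For any other $y$, the point $y-R\mathbf 1$ lies outside $\mathbb N^U$, so it belongs to both $I_t^0$ and $F_t$.

The proof of (4.1) applies to the layers of $I$ as well. So it is likely that at all times $u\le T$,
$$F_{\lfloor u\rfloor}-R-K\subseteq I_u^0\qquad\text{and}\qquad I_u^{2Re_i}\subseteq F_{\lfloor u\rfloor}+R+K.\tag{5.4}$$

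*Step 2: barriers.* Divide time into periods $[js,(j+1)s]$, stopping at $T$. Put $B_0=G$. Given $B_{js}$, run the constrained process with the data (5.2) from $B_{js}$ at time $js$, and let $B_t$ be its median for $js<t\le(j+1)s$.

By the *barrier with shift $r$ in layer $a$* we mean this process with its start, floors and ceiling shifted by $r$, driven by the visits to the cells $(y,a)$. Let
$$\mathcal S=\{0,\dots,2R-1\}^W\qquad\text{and}\qquad r_j=R+(j+1)K.$$
In period $j$ we use the following barriers:

- a lower barrier $X^-$ in layer $0$, with shift $-r_j$;
- for each $a\in\mathcal S$, an upper barrier $X^a$ in layer $a$, with shift $r_j+2K(2dR-|a|)$.

There are $O(R)$ periods and $O(n^d)$ barriers in all. By Lemma 4.2, it is likely that each barrier stays within $K$ of the corresponding shift of $B_{\lfloor u\rfloor}$ throughout its period. Assume this and (5.4). The shifts of adjacent upper barriers differ by $2K$, so at all times
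$$X^{a+e_i}\subseteq X^a\qquad\text{whenever }a,\ a+e_i\in\mathcal S.\tag{5.5}$$

*Step 3: comparison.* We claim that $X^-\subseteq I^0$, and $I^a\subseteq X^a$ for every $a\in\mathcal S$, at all times. This holds at time $0$. It survives the change from one period to the next, because every shift moves outward by $K$. It remains to check a single visit to a cell $(y,a)$.

Suppose the visit adds $(y,a)$ to $I$. Then $y\in G$, and the lower neighbors of $y$ lie in $I^a\subseteq X^a$. So $X^a$ contains $y$ afterwards.

Suppose the visit removes $y$ from $X^a$ while $y$ stays in $I^a$. Since $y$ is outside the floor of $X^a$, we have $y\in\mathbb N^U$. No upper neighbor of $y$ lies in $X^a$, hence none lies in $I^a$. So the removal from $I$ was blocked by a cell $(y,a+e_i)\in I$ with $i\in W$. If $a+e_i\in\mathcal S$, then $y\in X^{a+e_i}$, which contradicts (5.5) just after the visit. Otherwise $y\in I^{2Re_i}$, and (5.4) puts $y$ in the floor of $X^a$, again a contradiction.

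For the lower barrier, suppose the visit adds $y\in\mathbb N^U$ to $X^-$. Then $(y,0)\in\Lambda$, and all its lower neighbors in $\mathbb N^d$ lie in layer $0$ and are present. So $I$ contains it afterwards. Suppose instead that the visit removes $(y,0)$ from $I$. Then no upper neighbor of $y$ lies in $X^-$. By (5.4) just after the visit, $y$ is outside the floor of $X^-$. So $X^-$ lacks $y$ afterwards. This proves the claim.

*Step 4: conclusion.* If $Y$ is driven by layer $0$, it too lies between $X^-$ and $X^0$, by monotonicity. All shifts are $O(RK)=O(\sqrt{nR}(\log n)^2)$. This proves (a) for $I_t^0$ and $Y_t$. The statement for $Q_t^0$ follows because a likely event has probability greater than $1/2$.

For (b), intersect the events in (a), over all $U$, with $\mathcal E(m+1,R)$. Let $x$ have $m$ coordinates $\ge2\Delta$, indexed by $U$. If some other coordinate is at least $R$, then $\mathcal E(m+1,R)$ gives the required implications. Otherwise, writing $x=(y,a)$, we have $(x-2\Delta\mathbf 1)_+=(y-2\Delta\mathbf 1,0)$. Both implications then hold because $I_t^0$ is within $2\Delta$ of $Q_t^0$. ∎

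### 5b. Proof of Theorem 1.3(b)

Apply Proposition 5.3 for $m=d,d-1,\dots,1$, starting with $R=1$. This shows that $\mathcal E(1,R_*)$ is likely for an integer $R_*$ of order $n^{1-2^{-d}}(\log n)^4$. Define
$$t_*=\min\{t\in\mathbb N:\ Q_t\subseteq[0,2R_*)^d\}.$$
We have $t_*\ge1$, since some cell of $\Lambda$ has a coordinate at least $(n-1)/d$. We have $t_*\le C_0n$, since $P(x\in I_{C_0n})\le C\lambda^{-|x|}$.

On $\mathcal E(1,R_*)$, the partition $I_{t_*-1}$ contains $R_*e_i$ for some $i$. By Lemma 2.4, this has probability at most $dC_1\lambda^{-R_*}$ under $\pi$. So $D(t_*-1)\ge1-C/n$.

On the same event $I_{t_*}\subseteq[0,3R_*)^d$, and hence $V(I_{t_*})\le e^{CR_*}$. Take $w$ to be a large constant multiple of $R_*$. Proposition 3.1, applied from time $t_*$, gives $P_\Lambda(\tau>t_*+w)\le C/n$. Now use (2.1). ∎

Combining these bounds with (2.1) also shows that it is likely that
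$$t_*-1<\tau\le t_*+w.\tag{5.6}$$

### 5c. The direction of the scan

**Proposition 5.7.** *Let $\Lambda$ be a box. Let $t_*^\uparrow$ and $t_*^\downarrow$ be the cutoff times of the lexicographic scan and of its reverse. Then $t_*^\uparrow=t_*^\downarrow+n+O(w)$.*

*Proof.* Start both chains at $\Lambda$. In the upward scan a cell is visited before its upper neighbors. By downward induction on $|x|$, the cell $x$ cannot change before sweep $n-|x|$.

Give the visit to $x$ in sweep $j+n-1-|x|$ of the upward scan the same mark as the visit to $x$ in sweep $j$ of the downward scan. This matching preserves the order of visits to equal or adjacent cells. So matched visits have the same outcome. The time $\tau$ is the sweep in which the origin is first removed, and hence $\tau^\uparrow=\tau^\downarrow+n-1$. Apply (5.6). ∎

## 6. The lead term constant

This section proves Theorem 1.3(c) by comparing cubes of different sizes. Only the random scan is considered. The comparison uses the doubling of variables of Crandall and Lions [CL]. For the link between monotone growth models and Hamilton–Jacobi equations, see Rezakhanlou [Re].

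### 6a. Flat surfaces

Extend heights to $y\in\mathbb R^m$ by
$$h_A(y)=\max\{r\in\mathbb R:\lceil y+r\mathbf 1\rceil\in A\}.$$
This function is decreasing in $y$ and satisfies $h_A(y+r\mathbf 1)=h_A(y)-r$. So it is $1$-Lipschitz in the maximum norm. As the process runs, each height makes jumps of size at most $1$ at rate at most $1$.

Influence spreads only along nearest neighbor paths whose cells are visited in order. The expected number of such paths of length $r$ that reach a given cell within time $s$ is at most $(2ms)^r/r!$. This defines the process with no floor or ceiling. It also gives *finite speed*: if the starts, floors and ceilings of two processes are ordered within distance $Cs$ of a cell, then the processes are ordered at that cell at time $s\ge1$, except with probability $e^{-s}$.

**Lemma 6.1.** *Let $\nu\in[0,1]^m$ have sum $1$. There is $v(\nu)\in[-1,1]$ such that the unconstrained process started at $\{z:\nu\cdot z\le\kappa\}$ has height*
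$$\kappa-\nu\cdot y-v(\nu)s+O(s^{2/3})$$
*at $y$ at time $s$, with probability tending to $1$ as $s\to\infty$, uniformly in $\nu$, $\kappa$ and $y$.*

*Proof.* Let $a_s$ be the mean height for $\kappa=0$ and $y=0$. By translation and monotonicity, the mean height in general is $\kappa-\nu\cdot y+a_s+O(1)$.

Let $r\ge s$ be large. By finite speed, we may freeze the cells outside a cube of side $O(r)$ when studying the surface within distance $Cr$ of one of its points. Freezing is the same as imposing a floor and a ceiling. So Lemma 4.2 shows that, with probability $1-O(r^{-3})$, all heights in that region at time $s$ are within $O(r^{2/3})$ of their means.

Take $r=s+s'$. At time $s$ the surface lies locally between two flat surfaces, and we restart from these. Finite speed gives
$$|a_{s+s'}-a_s-a_{s'}|\le C(s+s')^{2/3}.$$
The exceptional events contribute $O(1)$, because displacements are bounded by Poisson variables of mean $r$.

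Splitting repeatedly into nearly equal halves gives $|a_{js}-ja_s|\le Cjs^{2/3}$ for all positive integers $j,s$. Hence $a_s/s$ has a limit $-v(\nu)$, and $a_s=-v(\nu)s+O(s^{2/3})$. ∎

### 6b. Comparing two scales

Let $M$ be large, $1/2\le M'/M\le2$, and $T_0=C_0d$. Let $Y$ and $Y'$ be constrained processes in $\mathbb Z^m$, each started at its ceiling and having $O(M^d)$ free cells. Put
$$u(t,y)=M^{-1}Eh_{Y_{Mt}}(My).$$
Let $f(t,y)$ and $g(y)$ be the heights of the floor and ceiling of $Y$, rescaled in the same way. Define $u',f',g'$ from $Y'$ using $M'$. Both $u$ and $u'$ are $1$-Lipschitz in $t$ and in $y$.

**Lemma 6.2.** *Let $\delta\ge0$. If $f\le f'+\delta$ for $t\le T_0$ and $g\le g'+\delta$, then $u\le u'+\delta+CM^{-1/9}$ for $t\le T_0$.*

*Proof.* Let $\varepsilon=M^{-1/9}$, $\sigma=\varepsilon^2$ and $\eta=C_2\varepsilon$, where $C_2$ is a large constant. It suffices to show that, for $t,t'\in[0,T_0]$,
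$$u(t,y)-u'(t',y')-\frac{\|y-y'\|_2^2+(t-t')^2}{2\varepsilon}-\eta t\ \le\ \delta+10\varepsilon.\tag{6.3}$$

Suppose not. The left side is unchanged when a multiple of $\mathbf 1$ is added to both $y$ and $y'$. It is at most $\delta+\varepsilon$ when the diagonal through $My$ is far from the free cells, since there $u=f$. So it attains its maximum, at a point $(t,y,t',y')$.

Put $\nu=(y'-y)/\varepsilon$ and $b=(t-t')/\varepsilon$. Varying $y$ in the directions $-e_i$ and $\pm\mathbf 1$ shows that $\nu\ge0$ and $\sum\nu_i=1$. Comparing with $t'=t$ gives $|b|\le2$. It follows that
$$u(t,y)>u'(t,y)+\delta+7\varepsilon.$$
Since $u\le u'+\delta$ at time $0$, this forces $t,t'>\varepsilon$. For $r\in[t-\sigma,t]$ the hypotheses also give
$$f(r,y)\le u'(r,y)+\delta\le u(t,y)-6\varepsilon,\qquad g'(y')\ge u(t,y')-\delta\ge u'(t',y')+9\varepsilon.$$
Thus, on the scale $\sigma$, the floor of $Y$ is far from the surface point at $(t,y)$. Likewise the ceiling of $Y'$ is far from the surface point at $(t',y')$.

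By maximality, for $z$ within $O(\sigma)$ of $y$ and $z'$ within $O(\sigma)$ of $y'$,
$$u(t-\sigma,z)\le u(t,y)-\nu\cdot(z-y)-\sigma(b+\eta)+O(\varepsilon^3),$$
$$u'(t'-\sigma,z')\ge u'(t',y')-\nu\cdot(z'-y')-\sigma b-O(\varepsilon^3).$$
By Lemma 4.2, with probability tending to $1$ all rescaled heights are within $O(M^{-1/3})=O(\varepsilon^3)$ of their means. So at these earlier times $Y$ lies locally below a flat surface with normal $\nu$, and $Y'$ lies locally above one.

Run each process for rescaled time $\sigma$. The ceiling of $Y$ and the floor of $Y'$ only help these comparisons. Finite speed and Lemma 6.1 give
$$\sigma\,(b+\eta+v(\nu))\le O(\varepsilon^3)\qquad\text{and}\qquad\sigma\,(b+v(\nu))\ge-O(\varepsilon^3).$$
The implied constants do not depend on $C_2$ once $\eta\le1$. Subtracting gives $\eta=O(\varepsilon)$, a contradiction for large $C_2$. ∎

### 6c. Proof of Theorem 1.3(c)

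Let $Q$ and $Q'$ be the medians for cubes of sides $M$ and $M'$, where $1/2\le M'/M\le2$. For a nonempty set $U$ of coordinates, let $q_U(t,y)$ be the rescaled height of the layer $Q^0_{\lfloor Mt\rfloor}$. Define $q'_U$ similarly. We claim that for some $\beta=\beta(d)>0$,
$$|q_U-q'_U|=O(M^{-\beta})\qquad\text{for }t\le T_0.\tag{6.4}$$

We use downward induction on $m=\#U$, decreasing $\beta$ at each step. For $m=d$, the chains are themselves constrained processes, and (6.4) follows from Lemmas 4.2 and 6.2.

Suppose the difference is at most $\delta=M^{-\beta}$ for sets of size $m+1$, where $\beta<2^{-d}$. Apply Proposition 5.3 to the first cube with $R=\lceil3\delta M\rceil$, and to the second with $R'=\lceil\delta M'\rceil$. Its hypothesis holds because these exceed the respective values of $R_*$.

Let $i\notin U$ and $(y,Re_i)\in Q_{\lfloor Mt\rfloor}$, and put $y'=\lceil M'(y/M-\delta\mathbf 1)\rceil$. Since $M'(R/M-\delta)\ge R'$, the induction hypothesis for $U\cup\{i\}$ shows that either $y'\notin\mathbb N^U$ or $(y',R'e_i)\in Q'_{\lfloor M't\rfloor}$. Hence the floors (5.2) satisfy $f\le f'+\delta$. The rescaled ceilings differ by $O(1/M)$.

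Lemma 6.2 and Proposition 5.3(a) now give
$$q_U\le q_U'+C\sqrt\delta\,(\log M)^2+CM^{-1/9}.$$
Exchanging the two cubes completes the induction.

For $\#U=1$, (6.4) compares the lengths of the medians along the coordinate axes. At time $t_*(M)$ these lengths are at most $2R_*$ for the first cube. So at the same rescaled time they are $O(M^{1-\beta})$ for the second.

As in Section 5b, the second chain then empties within $O(M^{1-\beta})$ further sweeps, with probability tending to $1$. By (5.6) and symmetry,
$$\left|\frac{t_*(M)}{M}-\frac{t_*(M')}{M'}\right|=O(M^{-\beta}).$$
Summing over dyadic scales shows that $t_*(M)/M$ is a Cauchy sequence. Its limit is positive and finite by parts (a) and (b). ∎

## References

[AW] S. Arfaee and B. Wong, *Cutoff for q-deformed classical card shuffles in the type A Iwahori–Hecke algebra*, arXiv:2609.13570.

[BBHM] I. Benjamini, N. Berger, C. Hoffman and E. Mossel, *Mixing times of the biased card shuffling and the asymmetric exclusion process*, Trans. Amer. Math. Soc. **357** (2005), 3013–3029.

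[BPA] D. P. Bhatia, M. A. Prasad and D. Arora, *Asymptotic results for the number of multidimensional partitions of an integer and directed compact lattice animals*, J. Phys. A **30** (1997), 2281–2285.

[BR] A. Blanca and M. T. Rafid, *Mixing and cutoff for the systematic scan dynamics of the mean-field ferromagnetic Potts model*, arXiv:2607.09841.

[Bu] D. L. Burkholder, *Sharp inequalities for martingales and stochastic integrals*, Astérisque **157–158** (1988), 75–94.

[CL] M. G. Crandall and P.-L. Lions, *Two approximations of solutions of Hamilton–Jacobi equations*, Math. Comp. **43** (1984), 1–19.

[CMT] P. Caputo, F. Martinelli and F. L. Toninelli, *Convergence to equilibrium of biased plane partitions*, Random Structures Algorithms **39** (2011), 83–114.

[DR] P. Diaconis and A. Ram, *Analysis of systematic scan Metropolis algorithms using Iwahori–Hecke algebra techniques*, Michigan Math. J. **48** (2000), 157–190.

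[GM] J. Gaitonde and E. Mossel, *Comparison theorems for the mixing times of systematic and random scan dynamics*, arXiv:2410.11136.

[GPR] S. Greenberg, A. Pascoe and D. Randall, *Sampling biased lattice configurations using exponential metrics*, Proc. 20th ACM–SIAM Symposium on Discrete Algorithms (2009), 76–85.

[GRS] S. Greenberg, D. Randall and A. P. Streib, *Sampling biased monotonic surfaces using exponential metrics*, Combin. Probab. Comput. **29** (2020), 672–697.

[GZ] G. Garnier and B. Ziliotto, *Percolation games*, Math. Oper. Res. **48** (2023).

[LL] C. Labbé and H. Lacoin, *Cutoff phenomenon for the asymmetric simple exclusion process and the biased card shuffling*, Ann. Probab. **47** (2019), 1541–1586.

[NE] *Cutoff and a limit shape for the North-East model in the open ergodic regime*, arXiv:2612.15842.

[PW] Y. Peres and P. Winkler, *Can extra updates delay mixing?*, Comm. Math. Phys. **323** (2013), 1007–1016.

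[Re] F. Rezakhanlou, *Continuum limit for some growth models*, Stochastic Process. Appl. **101** (2002), 1–41.
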